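\documentclass{article}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\Br}{\operatorname{Br}}
\newcommand{\LBr}{\operatorname{LBr}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Picc}{\mathfrak{Pic}}
\newcommand{\pic}{\mathfrak{pic}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\op}{^{\mathrm{op}}}
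\newcommand{\sh}{^{\mathrm{sh}}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\mathfrak p}
\newcommand{\Ebar}{\overline E_h}

\title{Brauer groups of even periodic ring spectra\\ via \'etale local triviality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Let $R$ be an even periodic $\mathbb E_\infty$-ring with $\pi_0R$ regular. We prove that every Azumaya $R$-algebra is \'etale locally Morita equivalent either to $R$ or, where $2$ is invertible, to the Clifford algebra $R[\sqrt u]$. This is the periodic counterpart of the theorem of To\"en and Antieau--Gepner for connective rings, and it makes absolute Brauer groups in chromatic homotopy theory accessible to descent. In particular, we show that $\Br(KU)=0$ and $\Br(KO)=\Z/2$, that the Brauer group of $TMF$ is the local Brauer group of the derived moduli stack of elliptic curves, and that Morava E-theory splits every Azumaya algebra over the $E(h)$-local sphere, at all heights and primes. We also show that the non-algebraic $K(h)$-local Brauer classes of Hopkins and Lurie are represented only by torsion algebras.
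\end{abstract}

\tableofcontents

\section{Introduction}

In \cite{brs}, Baker, Richter and Szymik introduce the \emph{Brauer group} $\Br(R)$ of a commutative ring spectrum $R$. Its elements are Morita classes of Azumaya $R$-algebras; equivalently, they are the invertible compactly generated $R$-linear $\infty$-categories. The Brauer group of a discrete ring is computable because Azumaya algebras split over an \'etale cover, and so are classified by \'etale cohomology. The same is true of connective ring spectra:

\begin{thm*}[\cite{toen,ag}]
If $R$ is a connective $\mathbb E_\infty$-ring, then every Azumaya $R$-algebra is \'etale locally Morita equivalent to $R$.
\end{thm*}

The proof depends on the smoothness of a moduli stack of perfect modules, and is not available for the periodic rings of chromatic homotopy theory. There, descent has been used to compute the subgroup of classes that are \emph{assumed} to split over a given cover. Gepner and Lawson show that $\Br(KO\mid KU)=\Z/2$ \cite{gl}; Antieau, Meier and Stojanoska study the subgroup $\LBr$ of \'etale locally trivial classes for $KO$ and $TMF$ \cite{ams}; and Mor studies the $K(h)$-local classes split by Morava E-theory \cite{mor,mor-relative}. These methods say nothing about the remaining classes, and leave open even the group $\Br(KU)$. Moreover, there is good reason to expect such classes: Hopkins and Lurie show that the $K(h)$-local Brauer group of Morava E-theory is infinite at odd primes, even when the residue field is algebraically closed \cite{hl}.

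The aim of this paper is to determine the classes that descent leaves out. Call an $\mathbb E_\infty$-ring $R$ \emph{regular even periodic} if $\pi_*R$ vanishes in odd degrees, the product $\pi_2R\otimes_{\pi_0R}\pi_{-2}R\to\pi_0R$ is an isomorphism, and $\pi_0R$ is a regular Noetherian ring. If $2$ is invertible and $u\in\pi_2R$ is a unit, there is an Azumaya $R$-algebra $\Cl=R[\sqrt u]$ with
\[ \pi_*\Cl=\pi_*R\,[t]/(t^2-u),\qquad |t|=1, \]
and it is not \'etale locally trivial \cite{gl}. Our main theorem says that there are no other exceptions.

\begin{introthm}\label{A}
Let $R$ be regular even periodic, and let $A$ be an Azumaya $R$-algebra. Every point of $\Spec\pi_0R$ has an \'etale neighbourhood $R\to T$ over which one of the following holds:
\begin{enumerate}
\item $A\otimes_RT$ is Morita equivalent to $T$;
\item $2$ is invertible in $T$, there is a unit $u\in\pi_2T$, and $A\otimes_RT$ is Morita equivalent to $T[\sqrt u]$.
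\end{enumerate}
If $\Spec\pi_0R$ is connected, then the same alternative holds at every point. If in addition $2$ is not invertible in $\pi_0R$, then $\Br(R)=\LBr(R)$.
\end{introthm}

The theorem is false without the regularity assumption, as we show in Example~\ref{ex:singular}.

\subsubsection*{Brauer group computations}
Our first consequence is that the Brauer group of a periodic ring is algebraic.

\begin{introthm}[Section~\ref{sec:affine}]\label{B}
Let $R$ be regular even periodic, with $X=\Spec\pi_0R$ connected, and suppose that $\pi_2R$ contains a unit. Then every class in $\Br(R)$ is represented by an algebra whose homotopy groups are projective over $\pi_*R$. There is an exact sequence
\[ 0\to\Br(\pi_0R)\to\LBr(R)\to H^1_{\text{\'et}}(X,\Z/2)\to0, \]
and $\LBr(R)$ has index two in $\Br(R)$ if $2$ is invertible, and index one otherwise.
\end{introthm}

For example, the (uncompleted) Brauer group of Morava E-theory $E_h=E(\mathbb F_{p^h},\Gamma_h)$ has order four when $p$ is odd, and order two when $p=2$. Combining Theorem~\ref{A} with the relative and local computations mentioned above gives the following.

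\begin{introthm}[Section~\ref{sec:examples}]\label{C}
\begin{enumerate}
\item $\Br(KU)=0$.
\item $\Br(KO)\cong\Z/2$.
\item $\Br(TMF)\cong\LBr(\mathcal M_{\mathrm{ell}},\mathcal O^{\mathrm{top}})$. In particular, $\Br(TMF)$ is an infinite torsion group whose odd part is $\Z/3$.
\end{enumerate}
\end{introthm}

The group in (iii) is computed in \cite{ams} up to a finite $2$-group; we do not resolve this remaining ambiguity.

\subsubsection*{Chromatic localisations}
Write $\Ebar$ for Morava E-theory based on $\overline{\mathbb F}_p$. The relative Brauer groups for the maps from the local spheres to $\Ebar$ are the groups accessible to the Picard spectral sequence, as in \cite{mor}. We show that in the $E(h)$-local case the relative group is everything, and give a criterion in the $K(h)$-local case.

\begin{introthm}[Section~\ref{sec:examples}]\label{D}
Let $h\geq1$, and let $p$ be any prime.
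\begin{enumerate}
\item Every Azumaya algebra over $L_h\mathbb S$ is split by $\Ebar$. That is, $\Br(L_h\mathbb S)=\Br(L_h\mathbb S\mid\Ebar)$.
\item Let $A$ be an Azumaya algebra in $K(h)$-local $\Ebar$-modules. Then either $\pi_*A$ is a torsion $\pi_0\Ebar$-module, or $A$ is Morita trivial, or $p$ is odd and $A$ is Morita equivalent to $\Ebar[\sqrt u]$.
\end{enumerate}
\end{introthm}

Thus if a $K(h)$-local Azumaya algebra over the sphere has a Morava module of positive rank, then twice its class lies in the relative Brauer group; at $p=2$, the class itself does.

\subsubsection*{Methods for local triviality}
The idea comes from the differential graded setting. There, the category of modules over a $2$-periodic ring can be deformed by a \emph{curvature} $w\in\pi_{-2}R$, which produces the category of matrix factorisations of $w$ (see for example \cite{preygel}). The classes of \cite{hl} are of a similar nature. A matrix factorisation of $w$ is supported where $w$ vanishes, whereas an Azumaya algebra is supported everywhere; so one expects its curvature to be zero.

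We do not define a curvature for ring spectra. The quotients of $R$ are not commutative, and in residue characteristic two they need not even be homotopy commutative. Instead we work with one parameter at a time, and use full support in the following form: \emph{the Bockstein spectral sequence of an Azumaya algebra along a regular parameter never vanishes}. This shows first that the reduction of $A$ modulo a maximal ideal is a graded central simple algebra. It then shows that a simple module for the reduction lifts over a valuation ring. In higher dimensions the obstructions to lifting lie in torsion-free groups, so they can be computed at the generic point of a divisor, where we have just seen that they vanish. This splits $A$ over the completion, and we descend to the strict henselisation using purity for the classical Brauer group.

\subsection{Outline}
In Section~\ref{sec:fibre} we study the reduction of an Azumaya algebra modulo a maximal ideal. In Section~\ref{sec:complete} we construct a splitting over complete local rings, and in Section~\ref{sec:descent} we remove the completion and prove Theorem~\ref{A}. The remaining theorems are deduced in Section~\ref{sec:computations}.

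\subsection{Relation to other work}
The analogue of Theorem~\ref{A} for Picard groups is due to Baker and Richter \cite{br} (see also \cite{ms}): an invertible module over a regular even periodic ring is locally a shift of the unit. We use their theorem in Section~\ref{sec:descent}. The strategy of studying an Azumaya algebra through the Bockstein operations on its reduction, and then lifting, is that of Hopkins and Lurie \cite{hl}, who treat the $K(h)$-local problem at odd primes; our proof is independent of their results. The description of products on quotients in Lemma~\ref{lem:swap} is due to Strickland \cite{strickland}, and the first half of the proof of Proposition~\ref{prop:fibre} adapts a classical argument about differentiably simple rings \cite{block}. The cohomological description of $\LBr$ and the algebraic classes in Theorem~\ref{B} come from \cite{gl,ams}; what is new is that they exhaust the Brauer group.

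\subsection{Notation and conventions}
\begin{itemize}
\item We write $R_*=\pi_*R$, and $\otimes$ for the tensor product over $R$. It is not completed. Algebras are $\mathbb E_1$-algebras, modules are right modules, and $\Hom$ and $\End$ denote $R$-modules of maps.
\item An $R$-algebra $A$ is \emph{Azumaya} if it is a compact generator of $\Mod_R$ and the map $A\otimes A\op\to\End_R(A)$ is an equivalence.
\item A \emph{splitting module} for $A$ is a compact $A$-module $L$ such that the maps $R\to\End_A(L)$ and $\Hom_A(L,A)\otimes L\to A$ are equivalences. These are the same as $R$-linear equivalences $\Mod_R\simeq\Mod_A$. If one exists, we say that $A$ is \emph{split}.
\item Ideals, centres, commutators and derivations in graded algebras are understood in the graded sense.
\item We use the lifting theorem of \cite[\S3]{gl}: a graded Azumaya $R_*$-algebra is the homotopy ring of an Azumaya $R$-algebra. This provides the algebra $\Cl$.
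\item Localisations, \'etale extensions and completions of $\pi_0R$ lift to flat $\mathbb E_\infty$-$R$-algebras \cite{ha,sag}. Cohomology of schemes is \'etale cohomology.
\end{itemize}

\section{Azumaya algebras modulo the maximal ideal}\label{sec:fibre}

In this section and the next, $R$ is regular even periodic and $R_0$ is local, with maximal ideal $\m$ and residue field $k$. We fix a unit $u\in R_2$ and a regular system of parameters $x_1,\dots,x_d$, and write $k_*=k[u^{\pm1}]$. We also fix an Azumaya $R$-algebra $A$.

\subsection{Quotients and Bockstein spectral sequences}

Since $R$ is even, any $x\in\m$ is the image of $t$ under a map of $\mathbb E_2$-rings $\mathbb S[t]\to R$, where $|t|=0$; see \cite[\S3]{abm}, which builds on \cite{rotation}. Base change along this map is monoidal. Applying it to the $t$-adic filtration of $\mathbb S[t]$ makes the tower
\[ \cdots\xrightarrow{x}R\xrightarrow{x}R \]
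into a filtered $R$-algebra. In particular $R/x$ is an $R$-algebra, and the associated graded is $R/x\otimes_{\mathbb S}\mathbb S[\bar t]$.

It follows that for any $R$-algebra $E$, the Bockstein spectral sequence of the exact couple
\[ \pi_*E\xrightarrow{x}\pi_*E\to\pi_*(E\otimes R/x) \]
is multiplicative. Its pages $B_r(E)$ are graded $R_*$-algebras, with $B_1(E)=\pi_*(E\otimes R/x)$, and each $d_r$ is an odd derivation. The differential $d_1$ is induced by the Bockstein $R/x\to\Sigma R\to\Sigma R/x$. When $\pi_*E$ is finitely generated over $R_*$, we have the following standard facts.
\begin{itemize}
\item[(B1)] If $B_r(E)=0$ for some $r$, then $E[x^{-1}]=0$. Indeed $x^{r-1}\pi_*E=x^r\pi_*E$, and Nakayama's lemma applies.
\item[(B2)] If $d_1=\dots=d_{r-1}=0$, so that $B_r(E)=B_1(E)$, then the image of $d_r$ lies in the image of $\pi_*E\to B_1(E)$. If all differentials vanish, then $\pi_*E\to B_1(E)$ is surjective.
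\end{itemize}

We make this construction once and for all for each $x_i$, and define $R$-algebras
\[ S_j=R/x_1\otimes\dots\otimes R/x_j,\qquad S_0=R,\qquad K=S_d. \]
Thus $\pi_*S_j=\Lambda_j[u^{\pm1}]$, where $\Lambda_j=R_0/(x_1,\dots,x_j)$ is a regular local ring, and $\pi_*K=k_*$.

\begin{lem}\label{lem:finite}
\begin{enumerate}
\item If $M$ is a nonzero $R$-module, then $A\otimes M\neq0$.
\item An $A\otimes S_j$-module is compact if and only if its homotopy is finitely generated over $R_*$.
\item If $N$ and $N'$ are compact $A\otimes S_j$-modules, then $\pi_*\Hom(N',N)$ is finitely generated over $R_*$, and $x_1,\dots,x_j$ act nilpotently on it.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) holds because $R$ lies in the thick subcategory generated by $A$. Compact modules clearly have finitely generated homotopy. Conversely, if $\pi_*N$ is finitely generated then $N$ is compact over $S_j$, since $\pi_*S_j$ is Noetherian of finite global dimension. The bimodule $A$ is compact over $A\otimes A\op\simeq\End_R(A)$, by Morita theory. Hence $N\simeq N\otimes_AA$ lies in the thick subcategory generated by the induced module $N\otimes A$, which is compact. Part (iii) is clear for $N'=A\otimes S_j$, and so holds for all compact $N'$.
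\end{proof}

We will often use Nakayama's lemma in the following form: if $M$ is an $R$-module with finitely generated homotopy and $M\otimes R/x_i=0$, then $M=0$.

\subsection{The special fibre}

For an $R$-module $M$, write $H(M)=\pi_*(M\otimes K)$. The multiplication $\mu$ of $K$ gives a K\"unneth isomorphism
\[ H(M)\otimes_{k_*}H(M')\to H(M\otimes M'),\qquad y\otimes y'\mapsto y\times y'. \]
This makes $H$ a monoidal functor, but in general not a symmetric one. Let $Q_i\colon K\to\Sigma K$ be the Bockstein of the $i$-th factor of $K$, and for $I\subset\{1,\dots,d\}$ let $Q_I$ be the composite of the $Q_i$ with $i\in I$, in increasing order.

\begin{lem}[cf. \cite{strickland}]\label{lem:swap}
There are elements $c_{IJ}\in k_*$ such that the symmetry $M\otimes M'\simeq M'\otimes M$ acts by
\[ y\times y'\mapsto\sum_{I,J}\pm c_{IJ}\,Q_Iy'\times Q_Jy, \]
with signs depending only on degrees. Moreover $c_{\emptyset\emptyset}=1$, and $c_{I\emptyset}=c_{\emptyset I}=0$ for $I\neq\emptyset$.
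\end{lem}

\begin{proof}
The $k_*$-module $\pi_*\Hom_R(R/x_i,K)$ has a basis given by the canonical map and its composite with the Bockstein. By the K\"unneth isomorphism, the $Q_I$ form a basis of $\pi_*\Hom_R(K,K)$, and the maps $\mu\circ(Q_I\otimes Q_J)$ form a basis of $\pi_*\Hom_R(K\otimes K,K)$. Let $c_{IJ}$ be the coefficients of the opposite multiplication in this basis. The last claim holds because the opposite multiplication is unital.
\end{proof}

\begin{prop}\label{prop:fibre}
The ring $B=H(A)$ is a graded central simple $k_*$-algebra.
\end{prop}

\begin{proof}
The algebra $B$ is finite-dimensional, and nonzero by Lemma~\ref{lem:finite}. We first record what the two conditions defining an Azumaya algebra say about it.

Put $E_i=A\otimes\bigotimes_{l\neq i}R/x_l$. Then $Q_i$ is the first differential in the $x_i$-Bockstein spectral sequence of $E_i$, so it is a derivation of $B$ with square zero. We have $E_i[x_i^{-1}]\neq0$ by Lemma~\ref{lem:finite}(i). Hence $B_2(E_i)\neq0$ by (B1), and so $1$ is not in the image of $Q_i$. If $Q_iy$ were a unit, then its inverse would be a cycle and we would have $Q_i(y\,(Q_iy)^{-1})=1$. Therefore
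\begin{equation}\label{eq:nounit}
\text{the image of $Q_i$ contains no homogeneous unit.}
\end{equation}

Next, the action of $\End_R(A)$ on $A$ identifies $H(\End_R(A))$ with $\End_{k_*}(B)$, since $A$ is a perfect $R$-module. Since $A\otimes A\op\simeq\End_R(A)$, Lemma~\ref{lem:swap} shows that every $k_*$-linear endomorphism of $B$ is a sum of operators of the form
\begin{equation}\label{eq:operators}
y\mapsto\sum_{I,J}\pm c_{IJ}\,a\cdot Q_Iy\cdot Q_Jb,\qquad a,b\in B.
\end{equation}
In particular, a two-sided ideal that is stable under all the $Q_i$ is either $0$ or $B$.

We now show that $B$ is simple. Let $M$ be a maximal two-sided ideal, and choose $n$ with $M^n=M^{n+1}$. The Leibniz rule gives $Q_i(M^{n+1})\subset M^n$, so $M^n$ is stable under all the $Q_i$ and hence zero. Suppose that $M\neq0$. Then $Q_i(M)\not\subset M$ for some $i$. By the Leibniz rule again, $Q_i(M)+M$ is a two-sided ideal, so it is all of $B$. Thus $1=Q_im+m'$ with $m,m'\in M$ homogeneous. As $m'$ is nilpotent, $Q_im$ is a unit, contradicting \eqref{eq:nounit}. So $M=0$.

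Finally, let $z$ be a homogeneous central element. Each $Q_iz$ is central, and so is either zero or a unit, because $B$ is simple. By \eqref{eq:nounit} it is zero. The operator \eqref{eq:operators} therefore sends $1$ to $ab$ and $z$ to $\pm azb=\pm zab$. It follows that every homogeneous $k_*$-linear endomorphism $\phi$ of $B$ satisfies $\phi(z)=\pm z\,\phi(1)$. If $z$ were not in $k_*$, we could choose $\phi$ with $\phi(1)=0$ and $\phi(z)\neq0$. So $z\in k_*$.
\end{proof}

We say that $H(A)$ is a \emph{matrix algebra} if it is isomorphic to $\End_{k_*}(V)$ for a graded $k_*$-module $V$.

\begin{cor}\label{cor:dichotomy}
Suppose that $k$ is separably closed. Then either $H(A)$ is a matrix algebra, or $\operatorname{char}k\neq2$ and $H(A\otimes\Cl)$ is a matrix algebra. When $\operatorname{char}k\neq2$, the algebra $\Cl$ is not split.
\end{cor}

\begin{proof}
By the graded Wedderburn theorem, $H(A)=\End_D(V)$ for a graded division algebra $D$ with centre $k_*$. If $D$ is even, then $D_0$ is a central division algebra over $k$, and so $D=k_*$.

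Otherwise, choose $0\neq t\in D_1$. Conjugation by $t$ is an automorphism of the centre of $D_0$, of order at most two and with fixed field $k$. As $k$ is separably closed, the centre of $D_0$ is $k$, so $D_0=k$ and $D=k[t^{\pm1}]$. Since $t$ is not graded central, $\operatorname{char}k\neq2$.

The dimension of $H(A)$ over $k_*$ is a square in the first case and twice a square in the second. Tensoring with $\Cl$ doubles the dimension, and so exchanges the two cases. A split algebra has the form $\End_R(M)$, so its reduction has square dimension, whereas $H(\Cl)$ has dimension two.
\end{proof}

\section{Splitting over complete local rings}\label{sec:complete}

In this section we assume that $H(A)$ is a matrix algebra. Every $A\otimes K$-module is then a sum of shifts of a single module with simple homotopy, which we call \emph{simple}. Its endomorphism ring has homotopy $k_*$. Our aim is to lift this module through the algebras $A\otimes S_j$, one parameter at a time.

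\subsection{Thin modules}

\begin{defn}
A compact $A\otimes S_j$-module $L$ is \emph{thin} if the $A\otimes K$-module
\[ \overline L=L\otimes R/x_{j+1}\otimes\dots\otimes R/x_d \]
is simple.
\end{defn}

Note that for $A\otimes S_j$-modules $N$ and $N'$ we have
\begin{equation}\label{eq:basechange}
\Hom(N',N)\otimes R/x_{j+1}\otimes\dots\otimes R/x_d\simeq\Hom_{A\otimes K}(\overline{N'},\overline N).
\end{equation}

\begin{lem}\label{lem:thin}
Let $L$ be a thin $A\otimes S_j$-module.
\begin{enumerate}
\item If $L'$ is also thin, then $\pi_*\Hom(L',L)$ is free of rank one over $\Lambda_j[u^{\pm1}]$. When $L'=L$, it is generated by the identity.
\item If $N$ is compact and either $\Hom(N,L)=0$ or $\Hom(L,N)=0$, then $N=0$.
\item If $j=0$, then $L$ is a splitting module for $A$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that $M$ is an $R$-module with finitely generated homotopy, and that $M\otimes R/x_i$ is even. The long exact sequence and Nakayama's lemma show that $M$ is even, that $x_i$ acts injectively on $\pi_*M$, and that $\pi_*(M\otimes R/x_i)=\pi_*M/x_i$.

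For (i), shift $L'$ so that $\overline{L'}\simeq\overline L$, and apply this observation repeatedly to \eqref{eq:basechange}. We find that $M=\Hom(L',L)$ is even, and that $x_{j+1},\dots,x_d$ is a regular sequence on $\pi_0M$ with quotient $k$. Hence $\pi_0M\cong R_0/\mathfrak a$ is cyclic, and $R_0/\mathfrak a$ is a regular local ring of dimension $d-j$. In particular it is a domain, so the nilpotent elements $x_1,\dots,x_j$ vanish in it. Comparing dimensions gives $R_0/\mathfrak a=\Lambda_j$. When $L'=L$, the identity is a generator because it is nonzero modulo $\m$.

In (ii), equation \eqref{eq:basechange} shows that $\overline N=0$, so $N=0$ by Nakayama's lemma. In (iii) we have $\End_A(L)\simeq R$ by (i). The cofibre $N$ of $\Hom_A(L,A)\otimes L\to A$ is then compact and satisfies $\Hom(L,N)=0$, so it vanishes by (ii).
\end{proof}

\subsection{Lifting over a valuation ring}

\begin{prop}\label{prop:dvr}
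If $R_0$ is henselian and $d\geq1$, there is a thin $A\otimes S_{d-1}$-module.
\end{prop}

\begin{proof}
Write $x=x_d$. The endomorphism ring of a compact $A\otimes S_{d-1}$-module is a finite algebra over the henselian ring $R_0$. Hence every compact module is a finite sum of modules with local endomorphism rings. Since $(A\otimes S_{d-1})[x^{-1}]\neq0$ by Lemma~\ref{lem:finite}(i), we can choose a compact module $P$ such that $E=\End(P)$ has $\pi_0E$ local and $E[x^{-1}]\neq0$. We will show that $P$ is thin.

The first page of the $x$-Bockstein spectral sequence of $E$ is
\[ B_1(E)=\pi_*\End_{A\otimes K}(\overline P)\cong\End_{k_*}(W), \]
where $W$ is the multiplicity space of the simple module in $\overline P$. The image of $\pi_0E$ in $B_1(E)$ is a local ring, so it contains no idempotent other than $0$ and $1$.

Suppose that some differential is nonzero, and let $d_r$ be the first one. It is an odd $k_*$-linear derivation of $\End_{k_*}(W)$, so $d_r=[D,-]$ for a nonzero odd endomorphism $D$ of $W$. As $d_r^2=[D^2,-]$ vanishes, $D^2$ is a scalar. There are two cases.

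If $D^2\neq0$, then $D$ is invertible. Let $e$ be the projection onto the even part of $W$. Then $d_re=(1-2e)D$ is a unit, since $(1-2e)^2=1$. Therefore $B_{r+1}(E)=0$, contradicting (B1).

If $D^2=0$, decompose the complex $(W,D)$ as $W'\oplus W''$, where $D$ vanishes on $W'$ and $W''\neq0$ is contractible. The projection $e$ onto $W''$ equals $[D,s]$ for a contraction $s$ of $W''$. By (B2), the nonzero idempotent $e$ lies in the image of $\pi_0E$. So $e=1$, and again $B_{r+1}(E)=0$, a contradiction.

Hence all differentials vanish, and $\pi_*E\to\End_{k_*}(W)$ is surjective by (B2). The target therefore has no nontrivial idempotent in degree zero, so $W$ is one-dimensional.
\end{proof}

\subsection{Lifting in higher dimensions}

\begin{thm}\label{thm:complete}
If $R_0$ is complete and $H(A)$ is a matrix algebra, then $A$ is split.
\end{thm}

\begin{proof}
The simple module is a thin $A\otimes S_d$-module. By Lemma~\ref{lem:thin}(iii), it suffices to show that if $L$ is a thin $A\otimes S_j$-module with $j\geq1$, then there is a thin $A\otimes S_{j-1}$-module.

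Write $x=x_j$ and $\Lambda_*=\Lambda_j[u^{\pm1}]$, and let $\kappa$ be the fraction field of $\Lambda_j$. Let $F$ denote $L$ regarded as an $A\otimes S_{j-1}$-module; it is compact by Lemma~\ref{lem:finite}. For any $A\otimes S_{j-1}$-module $N$ we have
\[ \Hom(N,F)\simeq\Hom_{A\otimes S_j}(N\otimes R/x,L), \]
so $\pi_*\Hom(N,F)$ is a module over $\pi_*\End(L)=\Lambda_*$. We will build the lift as a limit of iterated extensions of $F$, in four steps.

\medskip\noindent(1) \emph{The generic point.}
Let $R'$ be the completion of the localisation of $R$ at the prime $(x_1,\dots,x_j)$, and denote base change to $R'$ by a prime. The ring $R'_0$ is complete regular local, with parameters $x_1,\dots,x_j$ and residue field $\kappa$. For compact $N$, flatness gives
\[ \pi_*\Hom(N',F')=\pi_*\Hom(N,F)\otimes_{\Lambda_j}\kappa. \]
By Proposition~\ref{prop:fibre}, $\pi_*(A'\otimes S_j)$ is central simple over $\kappa[u^{\pm1}]$. Its module $\pi_*L'$ has endomorphism ring $\kappa[u^{\pm1}]$, so this module is simple and the algebra is a matrix algebra. Proposition~\ref{prop:dvr} therefore applies over $R'$. After a shift, it gives a compact $A'\otimes S_{j-1}$-module $P$ with $P\otimes R/x\simeq L'$, and hence $P/x\simeq F'$.

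We have $\pi_*\Hom(P,F')=\kappa[u^{\pm1}]$, on which $x$ acts as zero. So $\pi_*\Hom(P/x^n,F')$ has a basis consisting of the reduction $P/x^n\to P/x$ and the Bockstein
\[ b_n\colon P/x^n\to\Sigma P\to\Sigma P/x. \]
The fibre of $b_n$ is $P/x^{n+1}$, by the octahedral axiom. Moreover
\begin{equation}\label{eq:bb}
\Sigma b_1\circ b_n=0,
\end{equation}
since $b_1$ vanishes on $P$.

\medskip\noindent(2) \emph{The endomorphisms of $F$.}
We claim that $\pi_*\Hom(F,F)$ is free over $\Lambda_*$ on the identity and a class $\beta\colon F\to\Sigma F$. Let $L_1$ be the fibre of the counit $F\otimes R/x\to L$, a map of $A\otimes S_j$-modules. As a map of $R$-modules the counit is split by the unit, so the underlying $R$-module of $L_1$ is $\Sigma L$. Thus $L_1$ is compact, and $\pi_*\overline{L_1}$ has the dimension of a simple module. So $L_1$ is thin. Now consider the fibre sequence
\[ \Hom(L,L)\to\Hom(F,F)\to\Hom(L_1,L). \]
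By Lemma~\ref{lem:thin}, the homotopy of each outer term is free of rank one over $\Lambda_*$. By (1), the middle term has generic rank two, with one even and one odd generator. The connecting map is therefore generically zero, and hence zero. This proves the claim.

\medskip\noindent(3) \emph{The tower.}
We construct compact $A\otimes S_{j-1}$-modules $N_n$, for $n\geq1$, such that
\begin{itemize}
\item $N_n'\simeq P/x^n$;
\item $\pi_*\Hom(N_n,F)$ is free over $\Lambda_*$ on classes $p_n\colon N_n\to F$ and $q_n\colon N_n\to\Sigma F$.
\end{itemize}
Start with $N_1=F$, $p_1=\mathrm{id}$ and $q_1=\beta$. Given $N_n$, define $N_{n+1}$ by the fibre sequence
\[ F\to N_{n+1}\xrightarrow{r_n}N_n\xrightarrow{q_n}\Sigma F. \]
By (1), the map $q_n'$ is a nonzero $\kappa$-multiple of $b_n$, so $N_{n+1}'\simeq P/x^{n+1}$. Likewise $\beta'$ is a multiple of $b_1$. The composite $\Sigma\beta\circ q_n$ therefore vanishes over $R'$, by \eqref{eq:bb}. It lies in the torsion-free $\Lambda_j$-module $\pi_{-2}\Hom(N_n,F)$, so it is zero.

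Thus precomposition with $q_n$ sends the basis $\mathrm{id},\beta$ of $\pi_*\Hom(F,F)$ to $q_n,0$. The long exact sequence now gives
\[ 0\to\Lambda_*\cdot p_n\xrightarrow{r_n^*}\pi_*\Hom(N_{n+1},F)\to\Lambda_*\cdot\beta\to0. \]
We take $p_{n+1}=p_nr_n$, and let $q_{n+1}$ be any lift of $\beta$.

\medskip\noindent(4) \emph{The limit.}
The classes $p_n$ and $q_n$ are adjoint to a map of $A\otimes S_j$-modules
\[ N_n\otimes R/x\to L\oplus\Sigma L. \]
It induces an equivalence on $\Hom(-,L)$, so it is an equivalence by Lemma~\ref{lem:thin}(ii). Since $p_nr_n=p_{n+1}$ and $q_nr_n=0$, these equivalences identify $r_n\otimes R/x$ with the projection onto $L$. Put $N=\lim_nN_n$. As $R/x$ is a perfect $R$-module, we obtain
\[ N\otimes R/x\simeq\lim_n\,(N_n\otimes R/x)\simeq L. \]

It remains to check that $N$ is compact. Each $N_n$ is killed by a power of $x$, so $N$ is $x$-complete and its homotopy groups are derived $x$-complete. The quotient $\pi_*N/x$ embeds in $\pi_*L$, and so is finitely generated. Choose a map from a finite free $R_*$-module to $\pi_*N$ that is surjective modulo $x$. Since $R_0$ is complete, its cokernel is derived $x$-complete and $x$-divisible, and so vanishes. By Lemma~\ref{lem:finite}(ii) the module $N$ is compact, and hence thin.
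\end{proof}

\section{Descent from the completion}\label{sec:descent}

\subsection{The torsor of splittings}

Let $R$ be any regular even periodic ring, and $A$ an Azumaya $R$-algebra. For an \'etale $R$-algebra $T$, write $\mathcal T_A(T)$ for the space of splitting modules for $A\otimes T$. Since module $\infty$-categories satisfy \'etale descent, $\mathcal T_A$ is a sheaf of spaces on the \'etale site of $\Spec R_0$. Where it is locally nonempty, it is a torsor for the sheaf of Picard spaces $\Picc$. By the theorem of Baker and Richter \cite{br} (see \cite[\S2.4]{ms}), the homotopy sheaves of $\Picc$ are
\begin{equation}\label{eq:pic}
\pi_s\Picc=\begin{cases}\Z/2&s=0,\\ \Gm&s=1,\\ \widetilde{R_{s-1}}&s\geq2.\end{cases}
\end{equation}
For $s\geq2$ these are quasi-coherent, and their sections on an affine are the homotopy groups of its Picard space. So $\Picc$ is the limit of its Postnikov tower, and the same holds for any torsor; see also \cite{gl,ams}.

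\begin{lem}\label{lem:spread}
If $A$ is split over the strict henselisation $R_\p\sh$, then it is split over an \'etale neighbourhood of $\p$.
\end{lem}

\begin{proof}
The ring $R_\p\sh$ is the filtered colimit of the \'etale neighbourhoods $T$ of $\p$. A splitting module is compact, so it descends to a compact $A\otimes T$-module $L$ for some $T$. The cofibres of the two maps in the definition of a splitting module for $L$ are compact and vanish in the colimit, so they vanish at a finite stage.
\end{proof}

\subsection{Strictly henselian rings}

We will need two classical purity theorems. Let $U$ be the punctured spectrum of a strictly henselian regular local ring of dimension at least two. Then
\begin{equation}\label{eq:purity}
H^1(U,\Z/2)=0\qquad\text{and}\qquad H^2(U,\Gm)=0.
\end{equation}
The first is Zariski--Nagata purity \cite[X.3.4]{sga2}, and the second is purity for the Brauer group, whose proof was completed by \v Cesnavi\v cius \cite[Theorem~1.3]{cesnavicius}.

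\begin{thm}\label{thm:henselian}
Suppose that $R_0$ is strictly henselian and that $H(A)$ is a matrix algebra. Then $A$ is split.
\end{thm}

\begin{proof}
We argue by induction on $d=\dim R_0$. For $d=0$ the simple module is thin, and for $d=1$ Proposition~\ref{prop:dvr} provides a thin $A$-module. In both cases $A$ is split by Lemma~\ref{lem:thin}(iii).

Suppose that $d\geq2$. Let $\widehat R$ be the completion of $R$, and let $U$ and $\widehat U$ be the punctured spectra of $R_0$ and $\widehat R_0$. By Theorem~\ref{thm:complete}, there is a splitting module $\widehat L$ for $A\otimes\widehat R$.

\medskip\noindent(1) \emph{The sheaf $\mathcal T_A$ is locally nonempty on $U$.}
Let $\p\in U$. By induction and Corollary~\ref{cor:dichotomy}, either $A$ or $A\otimes\Cl$ is split over $R_\p\sh$. Choose $\mathfrak q\in\widehat U$ above $\p$, and a map $R_\p\sh\to\widehat R_{\mathfrak q}\sh$ over $R$. As $A$ is split over the target and $\Cl$ is not, the second case cannot occur. Now apply Lemma~\ref{lem:spread}.

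\medskip\noindent(2) \emph{The restriction of $\widehat L$ to $\widehat U$ descends to $U$.}
Write $\pi_s$ for the sheaves \eqref{eq:pic}, on either scheme. We claim that for all $s\geq0$,
\begin{align*}
H^{s+1}(U,\pi_s)&\to H^{s+1}(\widehat U,\pi_s)&&\text{is injective, and}\\
H^s(U,\pi_s)&\to H^s(\widehat U,\pi_s)&&\text{is surjective.}
\end{align*}
For $s=0$ and $s=1$, injectivity follows from \eqref{eq:purity}. Surjectivity holds because $\widehat U$ is connected, and because $\Pic(\widehat U)=0$ by unique factorisation. For $s\geq2$, both maps are isomorphisms: for $i\geq1$ we have
\[ H^i(U,\mathcal O)\cong H^{i+1}_\m(R_0)\cong H^{i+1}_\m(\widehat R_0)\cong H^i(\widehat U,\mathcal O). \]

We now lift through the Postnikov tower of the torsor $\mathcal T_A|_U$. Suppose we have a section $\sigma_{s-1}$ of $\tau_{\leq s-1}\mathcal T_A$ over $U$, together with a path from its pullback to the image of $\widehat L$ over $\widehat U$. The obstruction to lifting $\sigma_{s-1}$ lies in $H^{s+1}(U,\pi_s)$. It vanishes on $\widehat U$, and hence is zero. The components of the space of lifts form a torsor for $H^s(U,\pi_s)$, and likewise over $\widehat U$. By surjectivity, we can choose the lift $\sigma_s$ so that the path lifts too. In the limit we obtain a point $L_U\in\mathcal T_A(U)$, and an equivalence between its pullback to $\widehat U$ and $\widehat L|_{\widehat U}$.

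\medskip\noindent(3) \emph{Gluing.}
Regard $L_U$ as an $A$-module by pushing forward along $U\to\Spec R_0$. Then $L_U\otimes K=0$. The equivalence in (2) gives a map $\widehat L\to L_U\otimes\widehat R$, which is an equivalence after inverting any $x_i$. Define an $A$-module by the pullback
\[ L=L_U\times_{L_U\otimes\widehat R}\widehat L. \]
Then $L\otimes K\simeq\widehat L\otimes K$, and $L[x_i^{-1}]\simeq L_U[x_i^{-1}]$ for each $i$. Since $\widehat R\otimes K\simeq K$, the map $L\otimes\widehat R\to\widehat L$ becomes an equivalence after tensoring with $K$, and after inverting any $x_i$. These functors are jointly conservative, so $L\otimes\widehat R\simeq\widehat L$.

As $\widehat R_0$ is faithfully flat over $R_0$, the homotopy of $L$ is finitely generated. So $L$ is compact by Lemma~\ref{lem:finite}(ii). It is thin because $L\otimes K\simeq\widehat L\otimes K$ is simple, and is therefore a splitting module.
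\end{proof}

\begin{proof}[Proof (Theorem~\ref{A})]
Let $\p\in\Spec R_0$. By Corollary~\ref{cor:dichotomy} and Theorem~\ref{thm:henselian}, either $A$ is split over $R_\p\sh$, or $2\notin\p$ and $A\otimes\Cl$ is split over $R_\p\sh$. Applying this to $\Cl$ itself shows that $\Cl\otimes\Cl$ is split there. So in the second case $A\otimes\Cl\op$ is split over $R_\p\sh$. Lemma~\ref{lem:spread} now gives the required \'etale neighbourhood.

The two alternatives are mutually exclusive at any point, since $\Cl$ is not split over a strict henselisation. Each holds on an open set, since \'etale maps are open. So if $\Spec R_0$ is connected, only one of them occurs. If $2$ is not invertible, there is a point of residue characteristic two, where it must be the first.
\end{proof}

We will call $A$ \emph{even} or \emph{odd} at a point, according to which alternative holds there. The proof shows that this parity is additive under tensor products.

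\begin{ex}\label{ex:singular}
Theorem~\ref{A} fails if $R_0$ is not regular. Let $R$ be the commutative differential graded algebra $\Q[x]/(x^3)[u^{\pm1}]$ with zero differential. Let $D$ be an endomorphism of $V=R_*\oplus\Sigma R_*$ of degree $-1$, defined over $\Q[u^{\pm1}]$, with $D^2=u^{-1}$. Let $A$ be $\End_{R_*}(V)$ with the differential $x[D,-]$.

Since $[D,-]$ is acyclic, $A$ is a sum of shifts of the cone of $x$, and so is a compact generator. The map $A\otimes A\op\to\End_R(A)$ is an isomorphism of underlying graded modules, so $A$ is Azumaya. Its reduction modulo $x$ has square dimension, so it is not locally equivalent to $\Cl$.

Suppose that $A\simeq\End_R(M)$ after an \'etale extension. The first differential in the $x$-adic spectral sequence of $M$ has the form $xD_M$, and $D_M^2=0$ because $x^2\neq0$. The first differential for $A$ is then $x[D_M,-]$. An odd inner derivation determines the element that induces it, so $D_M=D$. This is impossible, as $D^2\neq0$.
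\end{ex}

\section{Brauer group computations}\label{sec:computations}

\subsection{Periodic rings}\label{sec:affine}

\begin{proof}[Proof (Theorem~\ref{B})]
By Theorem~\ref{A}, parity is a homomorphism $\Br(R)\to\Z/2$ with kernel $\LBr(R)$. It is zero if $2$ is not invertible. Otherwise it is surjective, as $\Cl$ is odd.

The rest of the argument is as in \cite{gl,ams}. The assignment $A\mapsto\mathcal T_A$ is a homomorphism $\LBr(R)\to H^1(X,\pic)$, and is injective since a section of $\mathcal T_A$ is a splitting module. Quasi-coherent sheaves on $X$ have no higher cohomology, and the generator of $H^0(X,\Z/2)$ is realised by $\Sigma R$. So \eqref{eq:pic} gives an exact sequence
\[ 0\to H^2(X,\Gm)\to H^1(X,\pic)\to H^1(X,\Z/2). \]
It remains to realise both outer groups by graded Azumaya $R_*$-algebras, since these lift to $R$.

As $X$ is regular and affine, $H^2(X,\Gm)=\Br(R_0)$ by theorems of Grothendieck and Gabber \cite[Chapters~3 and~4]{cts}. The class of an Azumaya $R_0$-algebra $C$ is realised by $C[u^{\pm1}]$, whose even splitting modules give the gerbe of splittings of $C$.

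A class in $H^1(X,\Z/2)$ is a quadratic \'etale $R_0$-algebra $T$, with involution $\sigma$. Consider the graded algebra generated over $T[u^{\pm1}]$ by an element $t$ of degree one, with $t^2=u$ and $ta=\sigma(a)t$ for $a\in T$. \'Etale locally it is $\End_{R_*}(R_*\oplus\Sigma R_*)$, so it is Azumaya. The two local splitting modules are distinguished by which primitive idempotent of $T$ acts as the identity on the even part. Its class in $H^1(X,\Z/2)$ is therefore $T$.

These algebras and $\Cl$ generate $\Br(R)$. They have projective homotopy groups, and this property is preserved by tensor products and opposites.
\end{proof}

For Morava E-theory, $\pi_0E_h$ is a complete local ring with finite residue field. So $\Br(\pi_0E_h)=0$ and $H^1(X,\Z/2)=\Z/2$, which gives the orders stated in the introduction. Likewise, $\Br(\Ebar)$ is trivial for $p=2$, and is generated by the class of $\Cl$, of order two, for $p$ odd.

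\subsection{K-theory, modular forms and local spheres}\label{sec:examples}

\begin{proof}[Proof (Theorem~\ref{C})]
We have $\Br(\Z)=0$ and $H^1(\Spec\Z,\Z/2)=0$, and $2$ is not invertible in $\Z$. So $\Br(KU)=0$ by Theorem~\ref{B}. It follows that $\Br(KO)=\Br(KO\mid KU)$, and the latter group is $\Z/2$ by \cite[\S7]{gl}.

For (iii), recall from \cite{ams} that $\Br(TMF)\cong\Br(\mathcal M_{\mathrm{ell}},\mathcal O^{\mathrm{top}})$. The sections of $\mathcal O^{\mathrm{top}}$ on affine \'etale schemes over $\mathcal M_{\mathrm{ell}}$ are regular even periodic. By Theorem~\ref{A}, the parity of an Azumaya algebra is a locally constant function on $\mathcal M_{\mathrm{ell}}$. This stack is connected and has points of characteristic two, so every Azumaya algebra is even, and hence \'etale locally split. The final statement is the computation of $\LBr(\mathcal M_{\mathrm{ell}},\mathcal O^{\mathrm{top}})$ in \cite{ams}.
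\end{proof}

\begin{proof}[Proof (Theorem~\ref{D})]
The ring $\pi_0\Ebar$ is strictly henselian. So for (i), it suffices to show that the base change to $\Ebar$ of an Azumaya $L_h\mathbb S$-algebra $A$ is even, and we may check this at the generic point $\eta$. The strict henselisation $(\Ebar)_\eta\sh$ is a rational ring spectrum whose $\pi_0$ contains $\overline\Q$. Hence the map $L_h\mathbb S\to(\Ebar)_\eta\sh$ factors through $L_h\mathbb S\to\Q\to\overline\Q$. The Brauer group of $\overline\Q$ is trivial \cite{toen,ag}, so $A$ is split over $(\Ebar)_\eta\sh$.

In (ii), the algebra $A$ is a dualisable $K(h)$-local $\Ebar$-module, and so is a perfect $\Ebar$-module \cite[Proposition~10.11]{mathew-galois}. The completed and uncompleted tensor products of perfect modules agree, so $A\otimes A\op\simeq\End_{\Ebar}(A)$ in $\Mod_{\Ebar}$. Suppose that $\pi_*A$ is not torsion. Its support is closed and contains the generic point, so it is all of $\Spec\pi_0\Ebar$. Thick subcategories of perfect modules over a regular even periodic ring are classified by their supports \cite{mathew-thick}, so $A$ generates $\Mod_{\Ebar}$. Thus $A$ is an Azumaya $\Ebar$-algebra in the uncompleted sense. By the computation of $\Br(\Ebar)$ above, either $A$ is the endomorphism algebra of a perfect module, or $p$ is odd and $A\otimes\Cl\op$ is. Such an algebra is also $K(h)$-locally Morita trivial.
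\end{proof}

\end{document}
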